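\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathptmx}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{example}{\bf Example}

\title{Spin glass phases of the Edwards-Anderson model\\ have infinite susceptibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Gaussian Edwards-Anderson model on $\Z^d$, with or without a Gaussian external field, has no spin glass phase with square summable truncated correlations. If the local susceptibility has a finite moment of order $1/2$ in one metastate, then the metastate is unique and is concentrated on a single Gibbs measure. In particular, the pure states of the droplet and chaotic pairs pictures must be critical, in every dimension. For the ordered phase in zero field we obtain the exponent predicted by Fisher and Huse: point-to-set correlations cannot decay faster than $r^{-(d-1)/2}$. We also show that in this phase equilibrium relaxation is at best polynomial, and that the site and bond overlaps cannot both self-average at the rate of the central limit theorem.
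\end{abstract}

\section{Introduction}

Our starting point is an inequality of Chen and Panchenko \cite{CP}, which simplified and extended a theorem of Chatterjee \cite{Ch09}. Take two Edwards-Anderson systems at inverse temperature $\beta$ on a graph with bond set $E$, and let their Gaussian couplings have correlation $t<1$. Then the bond overlap $Q_{1,1}$ between the two systems satisfies
\begin{equation}
\e\bigl\la (Q_{1,1}-\la Q_{1,1}\ra)^2\bigr\ra\leq \frac{8}{\beta\sqrt{|E|(1-t)}}.
\label{eqCP}
\end{equation}
For two replicas of the same system, their method bounds the fluctuations of the site overlap when the spins are positively correlated. This leaves out a single spin glass, that is, the case $t=1$. There the thermal variance of the overlap, multiplied by the volume, dominates the spin glass susceptibility, and the interesting bounds are lower bounds.

In the mean field model, de Almeida and Thouless \cite{AT} found that the replica symmetric phase ends where this susceptibility diverges. On the lattice, the droplet theory \cite{FH86,FH88,BM} and the theory of replica symmetry breaking give very different accounts of the low temperature phase. Both predict, however, that this whole phase is critical, with infinite susceptibility and power law correlations (see \cite{FH86} and \cite{CGGPV}). A ferromagnet behaves differently, since its pure states have exponentially decaying correlations at low temperature. We will prove the prediction without assuming either theory.

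\smallskip
Let $I$ be the set of all sites and nearest neighbor bonds of $\Z^d$, viewed as subsets with one or two elements. For a finite set $A$ write $\sigma_A=\prod_{x\in A}\sigma_x$. We consider the formal Hamiltonian
\begin{equation}
H(\sigma)=\beta\sum_{e}g_e\sigma_e+h\sum_x g_x\sigma_x=\sum_{a\in I}\gamma_a g_a\sigma_a,
\label{Ham}
\end{equation}
with Gibbs weights $\exp H(\sigma)$. Here $\beta>0$, $h\geq 0$, the $g=(g_a)_{a\in I}$ are i.i.d. standard Gaussian, and $\gamma_a$ equals $\beta$ on bonds and $h$ on sites. For a probability measure $G$ on $\{-1,+1\}^{\Z^d}$ and a finite set $J\subset I$, let $G^J$ be the probability measure with
$$
dG^J\propto \exp\Bigl(-\sum_{a\in J}\gamma_ag_a\sigma_a\Bigr)dG.
$$
A random measure $G$, defined jointly with $g$, will be called a \emph{covariant state} if
\begin{enumerate}
\item[(i)] $G$ is almost surely a Gibbs measure for (\ref{Ham});
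\item[(ii)] the law of $(g,G)$ is translation invariant;
\item[(iii)] for each finite $J\subset I$, the pair $(G^J,g_{I\setminus J})$ is independent of $g_J$.
\end{enumerate}
The conditional law of $G$ given $g$ is then a metastate in the sense of Aizenman and Wehr \cite{AW}, and we identify two covariant states with the same metastate. Every subsequential limit in law of the Gibbs measures on tori is a covariant state. We write $\la\,\cdot\,\ra$ for the average under $G$ and its powers, and $\la f;f'\ra=\la ff'\ra-\la f\ra\la f'\ra$.

We call $(\beta,h)$ \emph{paramagnetic} if there is only one covariant state and this state is a function of $g$. All other points will be said to lie in a \emph{spin glass phase}. For instance, this is the case if $h=0$ and the Edwards-Anderson parameter
$$
q=\e\la\sigma_0\ra^2
$$
is positive in some covariant state. It is also the case if some metastate is not a point mass. The definition therefore includes the droplet, chaotic pairs and replica symmetry breaking pictures, which are reviewed in \cite{NS05}.

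\smallskip
Define the local susceptibilities by
\begin{equation}
S_a=\sum_{b\in I}\la\sigma_a;\sigma_b\ra^2,\qquad a\in I.
\label{defS}
\end{equation}
Our main result, Theorem \ref{ThMain} in Section \ref{SecMain}, is that in a spin glass phase \emph{every} covariant state satisfies
\begin{equation}
\e\sqrt{S_a}=\infty\quad\mbox{for some } a\in I.
\label{main1}
\end{equation}
When $h>0$ the bond variables can be eliminated, and Section \ref{SecField} gives the divergence of the usual spin glass susceptibility,
\begin{equation}
\chi_{SG}=\sum_{x\in\Z^d}\e\la\sigma_0;\sigma_x\ra^2=\infty.
\label{main2}
\end{equation}
A mixture of a few distinct states can have infinite susceptibility for trivial reasons. But whenever $G$ is a finite mixture, a randomly chosen pure component of $G$ is again a covariant state, so (\ref{main1}) and (\ref{main2}) hold inside the pure states.

In zero field we can say how fast the susceptibility diverges. Let $B_r=[-r,r]^d\cap\Z^d$ and let $\partial B_r$ be the set of bonds with exactly one endpoint in $B_r$. We will see in Section \ref{SecOverlap} that
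\begin{equation}
\sum_{e\in\partial B_r}\e\la\sigma_0;\sigma_e\ra^2\geq \frac{q}{\beta^2}\quad\mbox{for all } r\geq 0.
\label{main3}
\end{equation}
If $q>0$, it follows that the site overlap or the bond overlap in $B_r$ has thermal variance at least of order $r^{-(d-1)}$, rather than $r^{-d}$. In Section \ref{SecPTS} we obtain the lower bounds $r^{-(d-1)/2}$ for point-to-set correlations and $t^{-(d-1)/2}$ for equilibrium autocorrelations.

\smallskip
Let us compare this with earlier rigorous work. Chatterjee \cite{Ch23} proved that, at zero temperature, the influence of the worst boundary condition on a bond at distance $r$ is at least of order $1/r$. Itoi, Mukaida and Tasaki \cite{IMT} related several notions of spin glass order to one another. Aronow, Lopatto, Marinari and Parisi \cite{ALMP} showed that, in a Gaussian field below the de Almeida-Thouless line, $\chi_{SG}$ grows faster than any power of $d$ as $d\to\infty$. We are not aware of a previous proof, in any fixed dimension, that a spin glass phase cannot consist of exponentially clustering pure states arranged as in the droplet or chaotic pairs picture.

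Our results have three limitations. We do not prove that a spin glass phase exists on $\Z^d$, which is open for every $d\geq 2$. If $G$ has infinitely many pure components, our bounds concern $G$ and not its components. Finally, when $h=0$ we need both site and bond variables in (\ref{defS}), although Section \ref{SecOverlap} gives a substitute that involves spins only.

\smallskip
We will repeatedly use the Gaussian Poincar\'e inequality and its $L^1$ version, due to Maurey and Pisier \cite{Pisier}. For a smooth function $F$ of a standard Gaussian vector, they state that
\begin{equation}
\e(F-\e F)^2\leq \e|\nabla F|^2,\qquad \e|F-\e F|\leq \sqrt{\pi/2}\;\e|\nabla F|.
\label{Poinc}
\end{equation}
By (iii), we can apply them to $\la f\ra$ as a function of $g_J$ with $G^J$ held fixed. In that case
\begin{equation}
\frac{\partial}{\partial g_b}\la f\ra=\gamma_b\la f;\sigma_b\ra.
\label{deriv}
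\end{equation}
Throughout, $|x|$ is the maximum norm of $x\in\Z^d$.

\section{Divergence of the susceptibility}\label{SecMain}

We state the main result as a uniqueness criterion.

\begin{theorem}\label{ThMain}
Let $d\geq 1$, $\beta>0$ and $h\geq 0$. If some covariant state satisfies $\e\sqrt{S_a}<\infty$ for all $a\in I$, then $(\beta,h)$ is paramagnetic.
\end{theorem}

The proof studies what remains of a state after the couplings in a large box have been removed. Let $I_n=\{a\in I: a\subset B_n\}$, and let $\F_n$ be the $\sigma$-algebra generated by $G^{I_n}$ and $g_{I\setminus I_n}$. Then $\F_n$ is independent of $g_{I_n}$, and together they determine $(g,G)$. The sequence $\F_n$ is decreasing, and we set
$$
\T=\bigcap_{n\geq 1}\F_n.
$$
This $\sigma$-algebra is independent of $g$. It does not depend on the choice of the exhausting sequence $I_n$, so it is preserved by translations.

In general, $g$ and $\T$ together need not determine $G$, because the operations of intersection and join of $\sigma$-algebras do not commute. The first lemma shows that a finite susceptibility removes this obstruction.

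\begin{lemma}\label{LemProd}
If $\e\sqrt{S_a}<\infty$, then $\la\sigma_a\ra=\e(\la\sigma_a\ra\,|\,g,\T)$ almost surely.
\end{lemma}
\begin{proof}
Write $X=\la\sigma_a\ra$ and take $k<n$. Apply the second inequality in (\ref{Poinc}) to the variables $g_{I_n\setminus I_k}$, conditionally on $g_{I_k}$ and $\F_n$. This gives
\begin{equation}
\e\bigl|X-\e(X\,|\,g_{I_k},\F_n)\bigr|\leq \delta_k:=\sqrt{\pi/2}\;\e\Bigl(\sum_{b\notin I_k}\gamma_b^2\la\sigma_a;\sigma_b\ra^2\Bigr)^{1/2}.
\label{eqdelta}
\end{equation}
The right hand side does not depend on $n$, and $\delta_k\to 0$ by dominated convergence.

Now fix $k$. We can write $X=\Psi(g_{I_k})$, where for each fixed $u$ the variable $\Psi(u)$ is $\F_k$-measurable and bounded by $1$. Since $g_{I_k}$ is independent of $\F_k$,
$$
\e(X\,|\,g_{I_k},\F_n)=\e(\Psi(u)\,|\,\F_n)\big|_{u=g_{I_k}},
$$
and the same formula holds with $\T$ in place of $\F_n$. For each $u$, the backward martingale $\e(\Psi(u)|\F_n)$ converges in $L^1$ to $\e(\Psi(u)|\T)$. Integrating over $u$, we may let $n\to\infty$ in (\ref{eqdelta}) and get
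$$
\e\bigl|X-\e(X\,|\,g_{I_k},\T)\bigr|\leq\delta_k.
$$
Thus $X$ is an $L^1$ limit of variables that are measurable with respect to $(g,\T)$.
\end{proof}

The second lemma holds for all covariant states and shows that conditioning on $\T$ has no effect. It uses the fact that the disorder becomes strongly log-concave once it is gauged by a sample from the Gibbs measure. This fact is central to the recent papers \cite{AL,MMP,ALMP}. The conclusion is related to the single-replica equivalence of Newman, Read and Stein \cite{NRS}.

\begin{lemma}\label{LemTail}
For each $a\in I$ there is a function $m_a(g)$ such that $\e(\la\sigma_a\ra\,|\,g,\T)=m_a(g)$ in every covariant state.
\end{lemma}
\begin{proof}
Let $\psi$ be a bounded Lipschitz function of finitely many coordinates of $g$. Put $F(g,\sigma)=\psi(g)\sigma_a$ and
$$
\xi=\e(\la F\ra\,|\,\T).
$$
We will show that $\xi$ is a constant that does not depend on the state. Below, $K$ denotes constants depending only on $F$, $d$ and $\beta$.

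Let $H_n(g,\sigma)=\sum_{b\in I_n}\gamma_bg_b\sigma_b$ be the Hamiltonian in $B_n$ with free boundary condition, and let $Z_n(g)$ be its partition function. Denote by $P_n$ the joint law of the disorder and of one sample from this Gibbs measure. Its density is $\varphi(g)e^{H_n(g,\sigma)}/Z_n(g)$, where $\varphi$ is the standard Gaussian density on $\mathbb{R}^{I_n}$. Change variables to $w_b=g_b\sigma_b$. Since $Z_n(g)=Z_n(w)$, the pair $(w,\sigma)$ has density
$$
\varphi(w)\exp\Bigl(\sum_{b\in I_n}\gamma_bw_b-\log Z_n(w)\Bigr).
$$
Hence $\sigma$ is uniform and independent of $w$. Moreover, $\log Z_n$ is convex, so $w$ has a density $e^{-U}$ with $\nabla^2U\geq \mathrm{Id}$. Under such a density, a centered $L$-Lipschitz function has Laplace transform at most $e^{\lambda^2L^2/2}$ (see \cite{Ledoux}).

Let $F_x$ be the translate of $F$ by $x$, and let $X_n$ be the set of those $x$ for which $F_x$ depends only on $g_{I_n}$ and the spins in $B_n$. Then $|X_n|/|B_n|\to 1$. For arbitrary signs $\varepsilon_x$, consider
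$$
W=\sum_{x\in X_n}\varepsilon_x(F_x-P_nF_x).
$$
For fixed $\sigma$, this is a $K|B_n|^{1/2}$-Lipschitz function of $w$. For fixed $w$, flipping one spin changes it by at most $K$. Integrating first in $w$ and then using the bounded differences inequality in $\sigma$, we obtain
\begin{equation}
P_ne^{\lambda W}\leq \exp\bigl(K\lambda^2|B_n|\bigr)\quad\mbox{for all }\lambda>0.
\label{subG}
\end{equation}

Now let $\sigma$ be sampled from a covariant state $G$, and let $P_n'$ be the conditional law of $g_{I_n}$ and of the spins in $B_n$, given $\F_n$. If $\rho$ is the marginal of $G^{I_n}$ on $B_n$, then by (iii) the density of $P_n'$ is
$$
\varphi(g)\,\frac{\rho(\sigma)e^{H_n(g,\sigma)}}{\sum_{\sigma'}\rho(\sigma')e^{H_n(g,\sigma')}}.
$$
The measure $G^{I_n}$ is a Gibbs measure for a Hamiltonian in which the spins of $B_n$ enter only through the bonds of $\partial B_n$. Therefore $\rho(\sigma)\leq e^{2D}\rho(\sigma')$ for all $\sigma,\sigma'$, where $D=\beta\sum_{e\in\partial B_n}|g_e|$. It follows that $P_n'\leq e^{2D}P_n$. By Jensen's inequality and (\ref{subG}),
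$$
\lambda P_n'W\leq \log P_n'e^{\lambda W}\leq 2D+K\lambda^2|B_n|.
$$
This holds for all choices of signs at once, so we can let $\varepsilon_x$ be the sign of $P_n'F_x-P_nF_x$. We take $\lambda=n^{-1/2}$ and use $\e D\leq K|B_n|/n$ to get
$$
\sum_{x\in X_n}\e\bigl|\e(\la F_x\ra\,|\,\F_n)-P_nF_x\bigr|\leq \frac{K|B_n|}{\sqrt n}.
$$
By Jensen's inequality, the same bound holds with $\T$ in place of $\F_n$. By (ii), each variable $\e(\la F_x\ra|\T)$ has the same law as $\xi$. Consequently, the numbers $c_n=|X_n|^{-1}\sum_{x\in X_n}P_nF_x$ satisfy
$$
\e|\xi-c_n|\leq\frac{1}{|X_n|}\sum_{x\in X_n}\e|\xi-P_nF_x|\longrightarrow 0.
$$
So $\xi=\lim c_n$, which is a constant and does not depend on the state.

In particular, $\e\psi(g)\la\sigma_a\ra$ is the same in all covariant states, for every $\psi$. Hence so is the function $m_a(g)=\e(\la\sigma_a\ra|g)$. Finally, if $Y$ is bounded and $\T$-measurable, then
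$$
\e\, Y\psi(g)\la\sigma_a\ra=\e Y\;\e\psi(g)m_a(g)=\e\, Y\psi(g)m_a(g),
$$
because $\xi$ is constant and $\T$ is independent of $g$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMain}]
Let $G$ be the state in the hypothesis. By the two lemmas, $\la\sigma_a\ra=m_a(g)$ for all $a\in I$. Let $G'$ be any covariant state, with averages $\la\,\cdot\,\ra'$. Realize $G$ and $G'$ with the same $g$, conditionally independently given $g$. We will show that $G=G'$ almost surely.

Suppose that $\gamma_a>0$. Gaussian integration by parts and Lemma \ref{LemTail} give
$$
\gamma_a\bigl(1-\e(\la\sigma_a\ra')^2\bigr)=\e g_a\la\sigma_a\ra'=\e g_am_a(g).
$$
The same identity holds for $G$, so $\e(\la\sigma_a\ra')^2=\e m_a(g)^2$. Since $m_a(g)$ is a conditional expectation of $\la\sigma_a\ra'$, we conclude that
\begin{equation}
\la\sigma_a\ra'=m_a(g)=\la\sigma_a\ra\quad\mbox{whenever }\gamma_a>0.
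\label{eqone}
\end{equation}

We pass to higher correlations by differentiating in the couplings, as in \cite{NS24}. Assume that $\la\sigma_A\ra=\la\sigma_A\ra'$ almost surely for some finite set $A$, and let $e$ be a bond. By (iii) and conditional independence, the pair $(G^{\{e\}},G'^{\{e\}})$ is independent of $g_e$. For almost every value of this pair, $\la\sigma_A\ra$ and $\la\sigma_A\ra'$ are smooth functions of $g_e$ that agree almost everywhere. Their derivatives then agree as well, and (\ref{deriv}) and (\ref{eqone}) give $\la\sigma_A\sigma_e\ra=\la\sigma_A\sigma_e\ra'$. Starting from $A=\emptyset$, we see that all even correlations of $G$ and $G'$ coincide. The odd correlations will coincide too once we know that $\la\sigma_0\ra=\la\sigma_0\ra'$.

For $h>0$ this is part of (\ref{eqone}). For $h=0$, the global spin flip of $G$ is also a covariant state. Lemma \ref{LemTail} then gives $m_x=-m_x$, so $\la\sigma_x\ra=0$ for all $x$. Therefore
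$$
\e(\la\sigma_0\sigma_x\ra')^2=\e\la\sigma_0\sigma_x\ra^2=\e\la\sigma_0;\sigma_x\ra^2\longrightarrow 0\quad\mbox{as }|x|\to\infty,
$$
because $S_{\{0\}}$ is almost surely finite. Let $R$ be the site overlap in $B_r$ of two replicas from $G'$. Then
$$
\bigl(\e(\la\sigma_0\ra')^2\bigr)^2=\bigl(\e\la R\ra'\bigr)^2\leq \e\la R^2\ra'=\frac{1}{|B_r|^2}\sum_{x,y\in B_r}\e(\la\sigma_x\sigma_y\ra')^2\longrightarrow 0.
$$
Thus $\la\sigma_0\ra'=0$ as well.

We have shown that $G=G'$, so the covariant state is unique. Taking $G'$ to be a conditionally independent copy of $G$ shows that $G$ is a function of $g$.
\end{proof}

Here are three applications of Theorem \ref{ThMain}.

\begin{example}[Pure states]\label{ExPure}\rm
The map $G\mapsto G^J$ sends pure states bijectively to pure states, and it changes the weights in the decomposition of $G$ by positive factors (see Chapter 7 of \cite{Georgii}). So the event that $G$ has finitely many pure components belongs to $\T$. It is also translation invariant. Suppose that it has positive probability. Condition on it, and let $\widehat G$ be one of the pure components of $G$, chosen uniformly at random. Then $\widehat G^J$ is a uniformly chosen pure component of $G^J$, so $\widehat G$ is a covariant state.

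This gives an alternative for every covariant state in a spin glass phase. Either $G$ almost surely has infinitely many pure components, or its pure components satisfy (\ref{main1}). The droplet and chaotic pairs pictures both assert that $G$ is a mixture of two pure states related by the spin flip. Their pure states are therefore critical.
\end{example}

\begin{example}[Disorder chaos and chaotic size dependence]\rm
Build the models on tori of side $L$ from one family $g$, and let $G_L$ be their Gibbs measures. At a paramagnetic point, $(g,G_L)$ converges in law to $(g,G(g))$. Since the first coordinate does not change with $L$, this implies that $G_L\to G(g)$ in probability. For the two systems in (\ref{eqCP}), with disorders $g^1$ and $g^2$, we get
$$
\lim_{L\to\infty}\e\la Q_{1,1}\ra=\frac{1}{2d}\sum_{e\ni 0}\e\, m_e(g^1)m_e(g^2).
$$
The right hand side is continuous in $t\in[0,1]$, by continuity of the Ornstein-Uhlenbeck semigroup. So if $G_L$ fails to converge in probability, or if the mean bond overlap jumps at $t=1$, then (\ref{main1}) holds in every covariant state.
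\end{example}

\begin{example}[Approach to the transition]\rm
Suppose that $(\beta_n,h_n)\to(\beta,h)$ with $\beta>0$, and that each $(\beta_n,h_n)$ has a covariant state with $\max_a\e\sqrt{S_a}\leq K$. A subsequential limit of these states is a covariant state at $(\beta,h)$, and it obeys the same bound by Fatou's lemma. Hence $(\beta,h)$ is paramagnetic. In zero field, this shows that $q$ cannot be positive at a transition point unless the susceptibility diverges as the point is approached.
\end{example}

\section{Spin glass susceptibility in a random field}\label{SecField}

When $h>0$, varying the field at one site converts bond correlations into spin correlations.

\begin{theorem}\label{ThField}
If $h>0$, then every covariant state satisfies $\e S_a\leq K\chi_{SG}$ for all $a\in I$, where $K$ depends only on $d$ and $h$. Consequently, in a spin glass phase $\chi_{SG}=\infty$ in every covariant state.
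\end{theorem}
\begin{proof}
We claim that for any bounded function $f$ of the spins and any sites $x,y$,
\begin{equation}
\e\la f;\sigma_x\sigma_y\ra^2\leq K\bigl(\e\la f;\sigma_x\ra^2+\e\la f;\sigma_y\ra^2\bigr).
\label{convert}
\end{equation}
Applying this once for each bond among $a$ and $b$ in (\ref{defS}) proves the bound on $\e S_a$. The last statement then follows from Theorem \ref{ThMain}.

To prove (\ref{convert}), put $Y=\la f;\sigma_x\ra$. Differentiating with (\ref{deriv}) gives
\begin{equation}
\la f;\sigma_x\sigma_y\ra=\frac1h\frac{\partial Y}{\partial g_y}+\la\sigma_x\ra\la f;\sigma_y\ra+\la\sigma_y\ra Y.
\label{cumulant}
\end{equation}
So it is enough to bound the derivative of $Y$ in terms of $Y$. Fix $G^{\{y\}}$ and let
$$
\lambda=\frac{G^{\{y\}}(\sigma_y=1)}{G^{\{y\}}(\sigma_y=-1)},\qquad z=e^{2hg_y}.
$$
We may assume that $\lambda\leq 1$, since otherwise we can exchange the roles of the two values of $\sigma_y$ and replace $g_y$ by $-g_y$. The measure $G$ is a mixture of two fixed measures with weights $\lambda z/(1+\lambda z)$ and $1/(1+\lambda z)$. Therefore
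$$
Y=\frac{p(z)}{(1+\lambda z)^2}
$$
for a polynomial $p$ of degree at most two. It follows that
$$
\Bigl|\frac1h\frac{\partial Y}{\partial g_y}\Bigr|=2z\Bigl|\frac{\partial Y}{\partial z}\Bigr|\leq 2|zp'(z)|+4|p(z)|,
\qquad |Y|\geq\frac{|p(z)|}{(1+z)^2}.
$$
All norms on the three-dimensional space of such polynomials are equivalent. Integrating in $g_y$ only, we therefore have
$$
\e_{g_y}\bigl(2|zp'(z)|+4|p(z)|\bigr)^2\leq K\,\e_{g_y}\frac{p(z)^2}{(1+z)^4}\leq K\,\e_{g_y}Y^2,
$$
where $K$ depends only on $h$. Together with (\ref{cumulant}), this gives (\ref{convert}).
\end{proof}

\section{Slow self-averaging of the overlaps}\label{SecOverlap}

In this section $h=0$. The basic estimate uses the symmetry of the couplings on a surface. The same symmetry underlies the bound $\theta\leq (d-1)/2$ of Fisher and Huse \cite{FH86,FH88} on the exponent of domain wall free energies. We apply it to the magnetization instead of the free energy.

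\begin{theorem}\label{ThSum}
If $h=0$, then every covariant state satisfies, for all $r\geq 0$,
\begin{equation}
q\leq\beta^2\sum_{e\in\partial B_r}\e\la\sigma_0;\sigma_e\ra^2
\label{sum2}
\end{equation}
and
\begin{equation}
q\leq\beta\sqrt{\pi/2}\;\e\Bigl(\sum_{e\in\partial B_r}\la\sigma_0;\sigma_e\ra^2\Bigr)^{1/2}.
\label{sum1}
\end{equation}
\end{theorem}
\begin{proof}
Under $G^{\partial B_r}$ the box $B_r$ does not interact with its complement, so this measure is invariant under flipping all spins in $B_r$. The flip changes the sign of $\sigma_0$ and of each $\sigma_e$ with $e\in\partial B_r$. Hence, for fixed $G^{\partial B_r}$, the magnetization $\la\sigma_0\ra$ is an odd function of $g_{\partial B_r}$ and has mean zero. Now apply (\ref{Poinc}) and (\ref{deriv}), and note that $q\leq\e|\la\sigma_0\ra|$.
\end{proof}

Let $E_r$ be the set of bonds inside $B_r$. Consider the overlaps of two replicas from $G$,
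$$
R=\frac{1}{|B_r|}\sum_{x\in B_r}\sigma_x^1\sigma_x^2,\qquad Q=\frac{1}{|E_r|}\sum_{e\in E_r}\sigma_e^1\sigma_e^2.
$$
The next result is a counterpart of (\ref{eqCP}) at $t=1$, in the opposite direction.

\begin{theorem}\label{ThOverlap}
If $h=0$, then every covariant state satisfies, for all $r\geq 1$,
\begin{equation}
\Bigl(\e\bigl\la(R-\la R\ra)^2\bigr\ra\;\e\bigl\la(Q-\la Q\ra)^2\bigr\ra\Bigr)^{1/2}\geq\frac{q}{2d\,3^d\beta^2}\cdot\frac{r}{|B_r|}.
\label{overlapbound}
\end{equation}
\end{theorem}
\begin{proof}
Write $c_{ab}=\la\sigma_a;\sigma_b\ra$. This matrix is positive semidefinite, so
$$
|B_r|^2\bigl\la(R-\la R\ra)^2\bigr\ra=\sum_{x,y\in B_r}\bigl(c_{xy}^2+2c_{xy}\la\sigma_x\ra\la\sigma_y\ra\bigr)\geq\sum_{x,y\in B_r}c_{xy}^2.
$$
The same inequality holds for $Q$, with $E_r$ in place of $B_r$. By the Schur product theorem, the matrix $(\e c_{ab}^2)$ is also positive semidefinite. Denote the left hand side of (\ref{overlapbound}) by $\Delta$. The Cauchy-Schwarz inequality for this matrix gives
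$$
\sum_{x\in B_r}\sum_{e\in E_r}\e c_{xe}^2\leq |B_r||E_r|\Delta\leq d|B_r|^2\Delta.
$$
For each $x\in B_r$, the sets $x+\partial B_k$ with $0\leq k<r-|x|$ are disjoint subsets of $E_r$. By (\ref{sum2}) and translation invariance, each of them contributes at least $q/\beta^2$ to the double sum. The number of such pairs $(x,k)$ is
$$
\sum_{j=0}^{r-1}(2j+1)^d\geq\frac r2\,r^d\geq\frac{r|B_r|}{2\cdot 3^d},
$$
and (\ref{overlapbound}) follows.
\end{proof}

\begin{example}[A field at one site]\rm
Let $q>0$. Summing (\ref{sum2}) over $r$ and using translation invariance, we find a neighbor $y$ of the origin such that
$$
\sum_x\e\la\sigma_x;\sigma_0\sigma_y\ra^2=\infty.
$$
Now tilt $G$ by an independent Gaussian field of any strength $\varepsilon>0$ at the single site $y$. In the proof of Theorem \ref{ThField}, the equivalence of norms also bounds the values of $Y$ and of its derivative at $z=1$. So (\ref{convert}) holds with the original state on the left and the tilted state on the right. In the tilted state we therefore have
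$$
\sum_x\e\la\sigma_0;\sigma_x\ra^2+\sum_x\e\la\sigma_y;\sigma_x\ra^2=\infty.
$$
\end{example}

\begin{example}[The $\pm J$ model]\rm
Suppose instead that the $g_e$ are uniform on $\{-1,+1\}$. Changing the sign of $g_e$ changes $\la\sigma_0\ra$ by
$$
-\frac{\tau\la\sigma_0;\sigma_e\ra}{1-\tau\la\sigma_e\ra},\qquad \tau=\tanh(2\beta g_e),
$$
which is at most $\frac12(e^{4\beta}-1)|\la\sigma_0;\sigma_e\ra|$ in absolute value. Both inequalities in (\ref{Poinc}) hold on the discrete cube, with the discrete gradient and universal constants \cite{BLP}. So Theorems \ref{ThSum} and \ref{ThOverlap}, and part (b) of Theorem \ref{ThPTS} below, remain true for this model with different constants.
\end{example}

\section{Point-to-set correlations and relaxation}\label{SecPTS}

We return to general $h\geq 0$. For $a\in I$ containing the origin and $r\geq 1$, let $u_{a,r}$ be the conditional expectation of $\sigma_a$ under $G$ given the spins outside $B_r$. The point-to-set correlation is
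$$
v_a(r)=\e\la u_{a,r};u_{a,r}\ra.
$$
It measures the influence on $\sigma_a$ of a boundary condition drawn from $G$ itself. It is nonincreasing in $r$, and it tends to zero if $G$ is almost surely pure.

We also consider the heat bath Glauber dynamics, in which each spin is updated at rate one. Its semigroup $T_t$ is self-adjoint on $L^2(G)$. The equilibrium autocorrelation is the nonincreasing function
$$
C_a(t)=\e\la\sigma_a;T_t\sigma_a\ra=\e\la T_{t/2}\sigma_a;T_{t/2}\sigma_a\ra.
$$
We write $v_{\rm s}$ and $C_{\rm s}$ when $a=\{0\}$, and $v_{\rm b}$ and $C_{\rm b}$ for the maxima over the bonds containing the origin. Finally, set $v=\max(v_{\rm s},v_{\rm b})$ and $C=\max(C_{\rm s},C_{\rm b})$.

\begin{theorem}\label{ThPTS}
The following statements hold for every covariant state.
\begin{enumerate}
\item[(a)] In a spin glass phase,
\begin{equation}
\sum_{r\geq 1}r^{d/2-1}v(r)=\infty\quad\mbox{and}\quad\int_1^\infty t^{d/2-1}C(t)\,dt=\infty.
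\label{ptsA}
\end{equation}
\item[(b)] If $h=0$ and $q>0$, then for all $r\geq 1$,
\begin{equation}
v_{\rm s}(r)\,v_{\rm b}(r)\geq\frac{q^2}{\pi d\beta^2(4r+3)^{d-1}},
\label{ptsB}
\end{equation}
and $\liminf_{t\to\infty}t^{d-1}C_{\rm s}(t)C_{\rm b}(t)>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $a$ contain the origin, and let $b\in I$ contain a site $y$ with $|y|\geq 2r+2$. The boxes $B_r$ and $y+B_r$ are disjoint and no bond joins them. So they are conditionally independent given the remaining spins, and
$$
\la\sigma_a;\sigma_b\ra=\la u_{a,r};u_b'\ra,
$$
where $u_b'$ is the conditional expectation of $\sigma_b$ given the spins outside $y+B_r$. For any finite set $J$ of such indices $b$, two applications of the Cauchy-Schwarz inequality give
\begin{align}
\e\Bigl(\sum_{b\in J}\la\sigma_a;\sigma_b\ra^2\Bigr)^{1/2}
&\leq\e\Bigl(\la u_{a,r};u_{a,r}\ra\sum_{b\in J}\la u_b';u_b'\ra\Bigr)^{1/2}\nonumber\\
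&\leq\Bigl(v_a(r)\sum_{b\in J}\e\la u_b';u_b'\ra\Bigr)^{1/2}.
\label{twobox}
\end{align}
By translation invariance, each term of the last sum is at most $v(r)$, and it is at most $v_{\rm b}(r)$ if $b$ is a bond.

First take $a=\{0\}$ and $J=\partial B_{2r+1}$, which has $2d(4r+3)^{d-1}$ elements. Combining (\ref{twobox}) with (\ref{sum1}) gives (\ref{ptsB}).

Next, for $j\geq 0$ take $r=2^j$, and let $J$ consist of all $b$ that contain a site $y$ with $2^{j+2}\leq|y|<2^{j+3}$. These sets cover all but finitely many elements of $I$. Summing (\ref{twobox}) over $j$, we get
$$
\e\sqrt{S_a}\leq K+K\sum_{j\geq 0}2^{jd/2}v(2^j),
$$
where $K$ depends only on $d$. In a spin glass phase the series diverges, by Theorem \ref{ThMain}. Since $v$ is nonincreasing, this is the first statement in (\ref{ptsA}).

To pass to the dynamics we use finite speed of propagation, following Montanari and Semerjian \cite{MS}. Let $T_t^r$ be the semigroup of the dynamics in which the spins outside $B_r$ are frozen. Run the two dynamics from the same configuration, with the same clocks and the same update variables. A disagreement can reach $a$ by time $t$ only along a self-avoiding path of $r$ sites, ending in $a$, whose clocks ring in order. The union bound gives
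$$
\|T_t\sigma_a-T_t^r\sigma_a\|_\infty\leq 4\,\frac{(2dt)^r}{r!}\leq 4e^{-r}\quad\mbox{for } t=\frac{r}{2de^2}.
$$
The frozen dynamics preserves the conditional Gibbs measure in $B_r$. Thus $u_{a,r}$ is also the conditional expectation of $T_t^r\sigma_a$ given the spins outside $B_r$. Conditioning does not increase the variance, so
$$
\sqrt{v_a(r)}\leq\sqrt{C_a\bigl(r/(de^2)\bigr)}+4e^{-r}.
$$
Since $C_a$ is nonincreasing and bounded by $1$, both statements about autocorrelations now follow from the corresponding statements about $v_a$.
\end{proof}

\noindent
\textbf{Remark.} Part (b) implies that $v(r)\geq c\,r^{-(d-1)/2}$ and $C(t)\geq c\,t^{-(d-1)/2}$ for large $r$ and $t$. By Example \ref{ExPure}, these bounds apply inside the pure states of the droplet picture. In that picture a droplet of diameter $r$ is thermally active with probability of order $r^{-\theta}$, and its boundary contains about $r^{d_s}$ bonds. One then expects $v_{\rm s}(r)\approx r^{-\theta}$ and $v_{\rm b}(r)\approx r^{-\theta-(d-d_s)}$. For these exponents, (\ref{ptsB}) reads
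$$
\theta\leq\frac{d_s-1}{2}\leq\frac{d-1}{2}.
$$
This contains the bound of Fisher and Huse, and it says that the chaos exponent $d_s/2-\theta$ of Bray and Moore \cite{BM} is at least $1/2$. The inequality (\ref{ptsB}) itself requires no scaling assumption.

\end{document}
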